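\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cX}{\mathcal X}
\newcommand{\cA}{\mathcal A}
\newcommand{\MI}{\mathsf I}
\newcommand{\En}{\mathsf H}
\newcommand{\fd}{\mathfrak d}
\newcommand{\Law}{\mathrm{Law}}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\mathrm d}
\newcommand{\step}[1]{\medskip\noindent{\bf (Step #1)}}

\begin{document}
\title{The strict inequality $\gamma>1$ for the two-dimensional polymer measure via the entropy method}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the susceptibility exponent $\gamma$ of the two-dimensional Edwards polymer measure is strictly larger than its mean-field value $1$, for every coupling constant $\lambda>0$. The same holds for a general class of rotation-invariant repulsive chains in the plane, which includes the chain of hard discs with Gaussian bonds. The proof uses no expansion and no exact solution. We show that if $\gamma$ were close to $1$, then at most scales the chain could not transmit an orientation from one part to another. This forces a chain of length $N$ in $\R^d$ to have size at least $N^{2/d-\e}$ and at most $N^{1-c}$, which is impossible for $d=2$. For the three-dimensional polymer measure we obtain that the surface exponent $\gamma_1$ exceeds its mean-field value $1/2$, and that $\gamma>1$ unless the size exponent is at least $2/3$.
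\end{abstract}

\noindent{\bf Key words:} Polymer measure, Edwards model, critical exponents, mutual information, pivot transformation, excluded volume.

\section{Introduction}

\subsection{Polymer measure}

Edwards \cite{Edw65} described a polymer chain of length $T$ in a good solvent by the formal measure
\[
P_T(\dd\omega)\propto\exp\Big(-\lambda\iint_{0<s<t<T}\delta_0(\omega_t-\omega_s)\,\dd s\,\dd t\Big)\nu_0(\dd\omega).
\]
Here $\nu_0$ is the $d$-dimensional Wiener measure and $\lambda>0$. For $d=2,3$ the double integral is infinite and has to be renormalized.

For $d=2$, replace $\delta_0$ by the heat kernel $p_a$ and subtract the mean. As $a\searrow0$ the result converges in $L^2(\nu_0)$ to a variable $Y_T$, and $e^{-\lambda Y_T}$ is integrable for all $\lambda>0$ \cite{Var69,LeG85}. We set
\begin{equation}\label{eq:Z2}
Z_T=\int\exp\Big(-\lambda Y_T-\frac{\lambda}{2\pi}T\log T\Big)\dd\nu_0,\qquad P_T\propto e^{-\lambda Y_T}\nu_0 .
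\end{equation}

For $d=3$ the measure is singular to $\nu_0$. It was constructed by Westwater \cite{Wes80} and by Bolthausen \cite{Bol93}, whose method Albeverio and Zhou extended to all $\lambda$. Let $J^\e_{0,T}$ be the double integral restricted to $t-s\ge\e$, and put
\begin{equation}\label{eq:Z3}
M^\e_T=\exp\big(-\lambda J^\e_{0,T}+\lambda T\kappa_1(\e)-\lambda^2T\kappa_2(\e)\big)\nu_0 ,
\end{equation}
with the counterterms $\kappa_1,\kappa_2$ of \cite[Section 1.1]{AKLN}. As $\e\searrow0$, $M_T^\e$ converges weakly to a finite measure, whose mass is $Z_T$ and whose normalization is $P_T$. Albeverio, Kusuoka, Liang and Nakashima \cite{AKLN} proved the quasi-invariance of this measure and constructed its stochastic quantization. Their paper also gives the history of the model.

These results concern a chain of fixed length. The model was introduced in order to understand long chains, and the limit $T\to\infty$ is our subject. By Brownian scaling it is equivalent to the limit $\lambda\to\infty$ at $T=1$. We let $T=N$ run through the integers, and write $E_N$ for the expectation under $P_N$.

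\subsection{Critical exponents}

Since the interaction is repulsive, $Z_{m+n}\le Z_mZ_n$. Hence $\mu=\lim Z_N^{1/N}$ exists and $Z_N\ge\mu^N$. (For $d=2$ this subadditivity underlies the lower tail estimates for $Y_1$ in \cite{BC04}.) With $Z_0=1$, put
\[
a_N=\log(Z_N\mu^{-N})\ge0,\qquad \chi_N=\sum_{n=0}^Ne^{a_n},\qquad D_N=\max_{n\in\{0,\dots,N\}}|\omega_n| ,
\]
and define the susceptibility exponent and the size exponent by
\[
\gamma=\liminf_{N\to\infty}\frac{\log\chi_N}{\log N}\ge1,\qquad \nu_*=\limsup_{N\to\infty}\frac{\log E_ND_N}{\log N}.
\]
For a chain attached to a wall, let $Z_N^+=Z_NP_N(\omega^{(1)}_n\ge0,\ n=1,\dots,N)$, where $\omega^{(1)}$ is the first coordinate. The surface exponent is
\[
\gamma_1=\limsup_{N\to\infty}\frac{\log\chi_N^+}{\log N},\qquad \chi_N^+=\sum_{n=0}^NZ_n^+\mu^{-n}.
\]
Brownian motion has the mean-field values $\gamma=1$ and $\nu_*=\gamma_1=\frac12$. For $\lambda>0$ the exponents are expected to be those of the self-avoiding walk. These are $\gamma=43/32$, $\nu_*=3/4$ for $d=2$ \cite{Nie82}, and $\gamma\approx1.157$, $\nu_*\approx0.588$ for $d=3$; see the survey \cite{Sla19}.

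The one-dimensional Edwards model is well understood \cite{HHK97}. For lattice walks, mean-field behaviour is proved for $d\ge5$ \cite{BS85,HS92}, and a logarithmic correction is proved for $d=4$ at weak coupling \cite{BBS15}. Slade \cite{Sla18} proved $\gamma>1$ for weakly self-avoiding walks with long-range steps, slightly below their upper critical dimension. The honeycomb lattice is special because of the parafermionic observable of \cite{DS12}, and the size exponent $3/4$ on that lattice has been announced in \cite{OAI26}. On $\Z^2$ and $\Z^3$ there are upper bounds on $a_N$ \cite{Hut18,Lu26} and on the displacement \cite{DH13,APPP26}. For the Edwards model in $d=2,3$ we know of no published improvement of the elementary bound $\gamma\ge1$.

\subsection{Main results}

\begin{theorem}\label{thm:2d}
Let $d=2$ and $\lambda>0$. There exists $\delta>0$ such that
\[
\sum_{n=0}^NZ_n\mu^{-n}\ge N^{1+\delta}\quad\text{for all large }N .
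\]
In particular $\gamma>1$, and $\sum_nZ_nz^n\ge c(1-z\mu)^{-1-\delta}$ for some $c>0$ and all $0\le z<1/\mu$.
\end{theorem}

\begin{theorem}\label{thm:3d}
Let $d=3$ and $\lambda>0$.
\begin{enumerate}
\item[(i)] If $\nu_*<2/3$, then $Z_N\ge N^\delta\mu^N$ for some $\delta>0$ and all large $N$. In particular $\gamma>1$.
\item[(ii)] Without any assumption, $\gamma_1>1/2$.
\end{enumerate}
\end{theorem}

Only a few properties of the model are used. Let $d\ge2$, $G=SO(d)$ and $\cX=C_0([0,1],\R^d)$, and let $B_r$ be the closed ball of radius $r$ about $0$. Let $\pi$ be a $G$-invariant probability measure on $\cX$. Let $\alpha$ be a Borel function from $C([0,1],\R^d)^2$ to $[0,\infty]$ which is unchanged when the same translation or rotation is applied to both arguments. Given pieces $X_i\in\cX$, set $S_0=0$, $S_i-S_{i-1}=X_i(1)$, and
\[
\alpha_{ij}=\alpha(S_{i-1}+X_i,\,S_{j-1}+X_j),\qquad U_N=\sum_{1\le i<j\le N}\alpha_{ij},\qquad Z_NP_N=e^{-U_N}\pi^{\otimes N},
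\]
where $P_N$ is a probability measure. We define $\mu,a_N,\chi_N$ as before, and $D_N=\max_{0\le n\le N}|S_n|$.

\begin{definition}
The pair $(\pi,\alpha)$ is an \emph{isotropic chain} if the following hold.
\begin{enumerate}
\item[(A1)] Under $\pi$, $x(1)$ has a density $p\in L^2(\R^d)$, and $e^{c|x(1)|^2}$ is integrable for some $c>0$.
\item[(A2)] $\mu>0$.
\item[(A3)] There are $G$-invariant Borel sets $\cX_*\subset\cX$ with $\pi(\cX_*)$ arbitrarily close to $1$, each with a constant $L_0<\infty$, such that
\[
\Leb\{z\in B_{L_0}:\alpha(x,z+y)\ge1/L_0\}\ge1/L_0\quad\text{for all }x,y\in\cX_* .
\]
\end{enumerate}
\end{definition}

For example, let the pieces be straight segments with standard Gaussian increments, and let $\alpha(x,y)=v(|x(0)-y(0)|)$. Here $v:[0,\infty)\to[0,\infty]$ has bounded support and is not almost everywhere zero. This includes the chain of hard discs. Conditions (A1) and (A3) are clear, and (A2) follows by restricting to steps with a large first coordinate.

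\begin{proposition}\label{prop:edw}
For $d=2,3$ and $\lambda>0$, the Edwards measures $P_N$ are those of an isotropic chain with $\pi=P_1$, whose partition functions are $Z_N/Z_1^N$.
\end{proposition}

The factor $Z_1^N$ does not affect $a_N$. The main work lies in the next two theorems.

\begin{theorem}\label{thm:lower}
For every isotropic chain and every $\e>0$ there exists $\delta>0$ such that, for all large $N$,
\[
a_N\le\delta\log N\quad\Longrightarrow\quad E_ND_N\ge N^{2/d-\e}.
\]
\end{theorem}

\begin{theorem}\label{thm:upper}
There is an absolute constant $c>0$ such that, for every isotropic chain and all large $N$,
\[
\chi_N\le N^{1+c}\quad\Longrightarrow\quad E_ND_N\le N^{1-c}.
\]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:2d}]
The argument applies to every isotropic chain in the plane. From $a_N\le a_n+a_{N-n}$ and the inequality of arithmetic and geometric means,
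\begin{equation}\label{eq:chi}
\chi_N\ge(N+1)e^{a_N/2}.
\end{equation}
Take $c$ from Theorem \ref{thm:upper}, and $\delta'$ from Theorem \ref{thm:lower} with $\e=c/2$. Put $\delta=\min(c,\delta'/2)$. If $\chi_N\le N^{1+\delta}$ for a large $N$, then $N^{1-c/2}\le E_ND_N\le N^{1-c}$, which is absurd. The last assertion follows from $\sum_nZ_nz^n\ge(z\mu)^N\chi_N$ with $N=\lceil(1-z\mu)^{-1}\rceil$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:3d}]
Part (i) is immediate from Theorem \ref{thm:lower}.

For (ii), suppose that $\gamma_1\le\frac12$. We use that the Edwards measure is invariant under time reversal. Cutting the chain at a minimum of $S^{(1)}$ gives $Z_n\le\sum_kZ^+_kZ^+_{n-k}$. So $\chi_N\le(\chi_N^+)^2\le N^{1+o(1)}$, and $a_N=o(\log N)$ by \eqref{eq:chi}. Theorem \ref{thm:lower} and rotation invariance now give $E_N\max_nS_n^{(1)}\ge N^{2/3-o(1)}$.

Under $P_N$ the law of each piece is at most $N^{o(1)}\pi$. So by (A1), steps longer than $\log N$ contribute $o(1)$ to this expectation. Moreover
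\[
P_N\big(S^{(1)}_k=\max_{n\le k}S_n^{(1)}\big)\le Z_k^+Z_{N-k}/Z_N\le N^{o(1)}Z_k^+\mu^{-k}.
\]
Summing over $k$ yields $E_N\max_nS^{(1)}_n\le N^{o(1)}\chi^+_N\le N^{1/2+o(1)}$, a contradiction.
\end{proof}

\begin{rem}
The constant $\delta$ is not explicit, and we do not prove that the exponents exist as limits. We have not obtained $\gamma>1$ for $d=3$ unconditionally: Theorems \ref{thm:lower} and \ref{thm:upper} leave open sizes between $N^{2/3}$ and $N^{1-c}$. The proofs use the connectedness of $G$, so they do not cover lattice walks.
\end{rem}

\subsection{Strategy of the proofs of Theorems \ref{thm:lower} and \ref{thm:upper}}

The quantity $a_N$ bounds the sum of the mutual information and the interaction energy between two halves of a chain. If $a_N\le\delta\log N$, then most dyadic scales receive a small share of this sum.

At such a scale we find three parts of the chain, any two of which are almost independent given the third. Lemma \ref{lem:sym} shows that a connected group must act almost trivially on the information common to three such parts. So one part can be rotated relative to another with little change in their joint law.

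For Theorem \ref{thm:lower} we apply this at a typical time of a stationary chain. At most scales the chain then resembles a freely jointed chain of blocks. These blocks seldom collide, because the interaction energy is small. It follows that their excluded volume grows almost like the square of their length. This volume never decreases, so the exceptional scales do no harm. It is also at most a constant times $(1+D_N)^d$, which gives the bound.

For Theorem \ref{thm:upper} a typical time is of no use, since the displacement might be produced by a small part of the chain. We choose a random time which follows the displacement. If $D_N$ is nearly $N$, this choice costs little entropy, and the chain is nearly straight around the chosen time at most scales. That contradicts Lemma \ref{lem:sym}.

Several ingredients are borrowed. The expansion of mutual information in Section \ref{sec:stat} is standard in the study of excess entropy \cite{CF03}. Lemma \ref{lem:liou} adapts the entropy criterion for the Liouville property \cite{KV83}. The hypothesis of Lemma \ref{lem:sym} is an approximate form of double Markovity \cite{CK11}. The principle that a broken continuous symmetry produces logarithmic entropy is known in physics \cite{MG11}. Pivot moves are familiar from simulation \cite{MS88}, and Section \ref{sec:upper} uses local entropy averages in the manner of \cite{HoS12}.

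\subsection{Organization of the paper}

Section \ref{sec:cond} contains the lemma on rotations. Section \ref{sec:stat} constructs the stationary chain and proves its approximate pivot invariance. Section \ref{sec:vol} establishes the growth of the excluded volume. Theorems \ref{thm:lower} and \ref{thm:upper} are proved in Sections \ref{sec:lower} and \ref{sec:upper}. The appendix contains an elementary density estimate and the proof of Proposition \ref{prop:edw}.

\section{Some estimates for conditional laws}\label{sec:cond}

We write $\En(R|R')$ for relative entropy, $\MI(A;C|B)$ for conditional mutual information, and $\|R-R'\|\in[0,1]$ for total variation distance. We freely use the chain rule, data processing, and the entropy inequality
\begin{equation}\label{eq:ent}
E_R\varphi\le\En(R|R')+\log E_{R'}e^\varphi .
\end{equation}
Let $P^A_b$ be the conditional law of $A$ given $B=b$, and set
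\[
\fd(A;C|B)=E\|P^A_{(B,C)}-P^A_B\| .
\]
This is the distance from $\Law(A,B,C)$ to the law which has the same $(A,B)$- and $(B,C)$-marginals and makes $A,C$ independent given $B$. So $\fd$ is symmetric in $A,C$, and it does not increase when $C$ is replaced by a function of $C$. Pinsker's inequality and the triangle inequality give
\begin{equation}\label{eq:d}
\fd(A;C|B)^2\le\MI(A;C|B),\qquad \fd(A;C|B)\le\fd(A;D|B)+\fd(A;C|B,D).
\end{equation}
If the joint law changes by $\e$ in total variation, then $P^A_B$ changes by at most $2\e$ on average. Hence $\fd$ changes by at most $4\e$.

\begin{lemma}\label{lem:sym}
Let $A,B,C$ take values in Polish spaces on which $G$ acts continuously, and let their joint law be invariant under the diagonal action. Assume that $\Law(A,B)$ and $\Law(C,B)$ are absolutely continuous with respect to the products of their marginals. If
\[
\fd(A;C|B)\le\eta,\qquad\fd(A;B|C)\le\eta,\qquad\fd(B;C|A)\le\eta ,
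\]
then $\|\Law(gA,B)-\Law(A,B)\|\le6\eta^{1/3}$ for every $g\in G$.
\end{lemma}

\begin{proof}
Put $\e=\eta^{1/3}$. We may assume $0<\e<\frac14$. Replacing $P^A_b$ by $\int_Gg^{-1}P^A_{gb}\,\dd g$, we may also assume that $P^A_{gb}=gP^A_b$, and likewise for the other conditional laws.

The hypothesis gives $E\|P^A_B-P^A_C\|\le2\eta$ and $E\|P^C_B-P^C_A\|\le2\eta$. Call $b$ good if $P^A_b\ll\Law(A)$, $P^C_b\ll\Law(C)$, and
\[
\int\|P^A_b-P^A_c\|\,P^C_b(\dd c)+\int\|P^C_b-P^C_a\|\,P^A_b(\dd a)\le\e^2 .
\]
The set of good points is $G$-invariant, and its probability is at least $1-4\e$. Fix a good $b$ and put
\[
\varphi(g)=\max\big(\|P^A_{gb}-P^A_b\|,\ \|P^C_{gb}-P^C_b\|\big).
\]
This function vanishes at the identity. It is continuous, because $G$ acts strongly continuously on $L^1$ of an invariant measure.

Suppose that $\|P^A_{gb}-P^A_b\|>2\e$, and let $\Gamma_b=\{c:\|P^A_c-P^A_b\|\le\e\}$. Then $\Gamma_b$ and $\Gamma_{gb}$ are disjoint. By Markov's inequality, $P^C_b(\Gamma_b)\ge1-\e$ and $P^C_{gb}(\Gamma_{gb})\ge1-\e$. Therefore $\|P^C_{gb}-P^C_b\|\ge1-2\e$. The same holds with $A$ and $C$ exchanged.

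Thus $\varphi$ takes no value in $(2\e,1-2\e)$. Since $G$ is connected, $\varphi\le2\e$. It follows that $E\|gP^A_B-P^A_B\|\le2\e+4\e$.
\end{proof}

\section{Some estimates for the stationary chain}\label{sec:stat}

Fix an isotropic chain and put $f=-\log\mu$. Intervals are intervals of integers, and $X_I=(X_i)_{i\in I}$.

\subsection{Construction}

\begin{proposition}\label{prop:Q}
There is a probability measure $Q$ on $\cX^\Z$, invariant under the shift and under $G$, with the following properties. Let $E$ be its expectation, $Q_N$ the law of $X_{(0,N]}$, and
\[
\beta_k=\MI(X_0;X_k|X_{(0,k)})+E\alpha_{0k}.
\]
Then $E\,\En(\Law(X_1|X_{\le0})|\pi)\le f$, and for all $N$,
\begin{equation}\label{eq:budget}
\En(Q_N|P_N)\le a_N,\qquad\sum_{k\ge1}\min(k,N)\beta_k\le a_N .
\end{equation}
\end{proposition}

\begin{proof}
For a law $R$ on $\cX^n$ put
\[
F(R)=\En(R|\pi^{\otimes n})+E_RU_n=\En(R|P_n)-\log Z_n .
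\]
This functional is nonnegative and convex. Its values on the marginals of $R$ on disjoint intervals sum to at most $F(R)$.

Let $R^M_n$ be the average of the marginals of $P_M$ on the $M-n+1$ intervals of length $n$. These intervals form $n$ families of disjoint intervals. Hence
\[
F(R^M_n)\le\frac{-n\log Z_M}{M-n+1}\longrightarrow nf\qquad(M\to\infty).
\]
The densities of $R_n^M$ are therefore uniformly integrable. Along a subsequence they converge weakly in $L^1(\pi^{\otimes n})$ for every $n$. The limits are consistent, shift-invariant and $G$-invariant, and they define $Q$. Since $F$ is convex and lower semicontinuous in $L^1$, it is weakly lower semicontinuous. So $F_n:=F(Q_n)\le nf$, which is the first inequality in \eqref{eq:budget}.

With $F_0=0$, stationarity gives $F_{k+1}-2F_k+F_{k-1}=\beta_k$. So the increments $F_{k+1}-F_k$ increase to a limit $f'\le f$, and
\[
\sum_k\min(k,N)\beta_k=\sum_{k=0}^{N-1}\big(f'-(F_{k+1}-F_k)\big)\le Nf-F_N\le a_N .
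\]
Finally, $E\,\En(\Law(X_1|X_{\le0})|\pi)=\lim_n\En(Q_n|\pi^{\otimes n})/n\le f$.
\end{proof}

Until the end of Section \ref{sec:lower} we work under $Q$. Put $e_m=\sum_{k>m}\beta_k$. For consecutive intervals $I_1,I_2,I_3$, the chain rule gives
\[
\MI(X_{I_1};X_{I_3}|X_{I_2})\le\sum_{i\in I_1,\,j\in I_3}\beta_{j-i}.
\]
In particular,
\begin{equation}\label{eq:markov}
\MI(X_{I_1};X_{I_3}|X_{I_2})\le\min(|I_1|,|I_3|)\,e_m\quad\text{if }|I_2|\ge m .
\end{equation}
From \eqref{eq:budget} we also get
\begin{equation}\label{eq:total}
\MI(X_{\le0};X_{(0,N]})\le a_N,\qquad\sum_{2^j\le N}2^je_{2^j}\le2a_N .
\end{equation}

\subsection{Pivot invariance}

For $0<k\le l$ let $Y_{k,l}=(S_k,X_{(k,l]})$. This is the part of the chain between times $k$ and $l$, together with its position relative to $S_0$.

\begin{lemma}\label{lem:liou}
Fix $N$ and put $\iota_k=\MI(X_1;Y_{k,k+N}|X_{\le0})$. Then
\begin{equation}\label{eq:iota}
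\MI(X_{(0,n]};Y_{n',n'+N}|X_{\le0})=\sum_{n'-n<k\le n'}\iota_k\qquad(0<n<n').
\end{equation}
Moreover $\sum_{k=2}^N\iota_k\le C+a_N+(d+1)E\log(1+|S_N|)$, with $C$ independent of $N$.
\end{lemma}

\begin{proof}
Given $X_{<i}$, knowing $S_{n'}$ is the same as knowing $S_{n'}-S_{i-1}$. So \eqref{eq:iota} follows from the chain rule and stationarity. In particular $\sum_{k=2}^N\iota_k\le\MI(X_{<N};Y_{N,2N})$.

Let $q(x)=c(1+|x|)^{-d-1}$ be a probability density. The last mutual information is at most the relative entropy of $\Law(X_{<N},S_N,X_{(N,2N]})$ with respect to $R=\Law(X_{<N})\otimes q\otimes Q_N$.

Let $Q'$ make $X_{<N}$, $X_N$ and $X_{(N,2N]}$ independent, with laws $\Law(X_{<N})$, $\pi$ and $Q_N$. By Proposition \ref{prop:Q} and \eqref{eq:total}, the relative entropy of $\Law(X_{\le2N})$ with respect to $Q'$ is at most $f+a_N$. Under $Q'$ the above triple has density $p(S_N-S_{N-1})/q(S_N)$ with respect to $R$. Therefore
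\[
\MI(X_{<N};Y_{N,2N})\le f+a_N+E\log^+p(X_N(1))-E\log q(S_N).
\]
By \eqref{eq:ent}, the third term is at most $f+\log(1+\|p\|_2^2)$.
\end{proof}

Let $g$ be an independent Haar distributed element of $G$, and set
\[
\Delta(m,n)=\|\Law(X_{(-n,0]},gY_{m,n})-\Law(X_{(-n,0]},Y_{m,n})\| .
\]
We call $m$ \emph{$(L,\eta)$-regular} if $\Delta(m,Lm)\le\eta$ and $me_m\le\eta$.

\begin{proposition}\label{prop:pivot}
For every integer $L\ge2$ and all $\eta,\e>0$ there exists $\delta>0$ with the following property. Let $N$ be large, $a_N\le\delta\log N$ and $E\log(1+|S_N|)\le2\log N$. Then at most $\e\log N$ of the numbers $m=2^j\le N$ fail to be $(L,\eta)$-regular.
\end{proposition}

\begin{proof}
Let $M$ be a large integer and $k_0=\lceil\log_2(2ML)\rceil$. Discarding $k_0$ values of $j$, we assume $2^{k_0}m\le N$. Put $n=Lm$. Choose a multiple $n'$ of $n$ in $(Mn,2Mn]$ for which the sum in \eqref{eq:iota} is at most $M^{-1}\sum_{Mn<k\le2Mn}\iota_k$. Set
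\[
A=Y_{m,n},\qquad B=X_{(-n,0]},\qquad C=Y_{n',N}.
\]
We estimate the three conditional informations.

First, $C$ is a function of $(A,X_{>n})$, and $(B,S_m)$ is a function of $X_{(-n,m]}$. So by \eqref{eq:markov},
\[
\MI(B;C|A)\le\MI(X_{(-n,m]};X_{>n}|X_{(m,n]})\le2ne_m .
\]

Second, $u(k)=\MI(X_{\le0};Y_{k,N})$ is nonincreasing in $k$ and lies in $[0,a_N]$. We have
\[
\MI(A;B|C)\le\MI(Y_{m,N};X_{\le0}|Y_{n',N})=u(m)-u(n')\le u(m)-u(2^{k_0}m).
\]

Third, by the chain rule, \eqref{eq:markov} and \eqref{eq:iota},
\[
\MI(A;C|B)\le\MI(X_{(0,n]};X_{\le-n}|B)+\MI(X_{(0,n]};C|X_{\le0})\le ne_m+\frac1M\sum_{Mn<k\le2Mn}\iota_k .
\]

Add these three quantities and $me_m$, and sum over $j$. The ranges $(Mn,2Mn]$ are disjoint. By \eqref{eq:total} and Lemma \ref{lem:liou}, for $\delta\le1$ and large $N$ the total is at most
\[
\Big((6L+2+k_0)\delta+\frac{2d+4}{M}\Big)\log N .
\]
Choosing first $M$ and then $\delta$, we make the bracket as small as we wish. Markov's inequality, \eqref{eq:d} and Lemma \ref{lem:sym} finish the proof. The absolute continuity required in that lemma holds because $\MI(A;B)$ and $\MI(C;B)$ are finite.
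\end{proof}

\begin{lemma}\label{lem:joint}
Suppose that $\Delta(m,n)\le\eta$.
\begin{enumerate}
\item[(i)] Let $t_0<\dots<t_k$ have gaps at least $m$, with $t_k-t_0\le n$. Put
\[
W_i=(S_{t_{i-1}+m}-S_{t_{i-1}},\,X_{(t_{i-1}+m,t_i]}).
\]
For independent Haar elements $g_i$, the laws of $(W_i)_{i\le k}$ and $(g_iW_i)_{i\le k}$ are within distance $k\eta$.
\item[(ii)] If $u\le t\le v-m$, $v-u\le n$ and $\Lambda\ge1$, then
\[
Q(|S_t-S_u|>\Lambda|S_v-S_u|)\le\Lambda^{-1}+\eta .
\]
\item[(iii)] Let $\Lambda',\e>0$, and let $M$ be large in terms of $\Lambda',\e,d$. If $b\ge m$, $u\le-Mb$, $v\ge Mb$ and $v-u\le n$, then
\[
Q(|S_v-S_u|\le\Lambda'|S_b|)\le\e+2M\eta .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By stationarity, rotating $W_i,\dots,W_k$ by a common Haar element changes the joint law by at most $\eta$. These $k$ operations are contractions in total variation. Their composition rotates the $W_i$ independently.

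(ii) Up to an error $\eta$, we may replace $S_v-S_u$ by $x+gy$, where $x=S_t-S_u$ and $y=S_v-S_t$. If $|x+gy|<|x|/\Lambda$, then the angle between $gy$ and $-x$ is at most $\arcsin(1/\Lambda)$. This has probability at most $1/\Lambda$.

(iii) Put $r_i=|S_{ib}-S_{(i-1)b}|$, which is almost surely positive. Let $N_i$ be the number of $i'$ with $|i'-i|\le M-2$ and $r_{i'}\ge r_i$. Among $M-1$ consecutive indices, fewer than $k$ have $N_i<k$. By stationarity, $Q(N_1<k)\le k/(M-1)$.

Apply (i) with the times $u$, $v$ and $ib$ for $|i|<M$. After the rotations, and on $\{N_1\ge k\}$, the conditional density of $S_v-S_u$ is at most $c_kr_1^{-d}$ by Lemma \ref{lem:dens}(i). Since $c_k\to0$, it suffices to choose $k$ large and then $M$ large.
\end{proof}

\section{Some estimates for the excluded volume}\label{sec:vol}

\subsection{Definitions}

For a finite set $A\subset\R^d$, a \emph{density on $A$} is a convex combination of the uniform probability densities of the balls $a+B_1$, $a\in A$. Set $V(\emptyset)=0$ and
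\[
V(A)=\max\{\|\varphi*\varphi\|_2^{-2}:\varphi\text{ is a density on }A\}.
\]
This quantity increases with $A$ and is invariant under rigid motions. A probability density $u$ has support of measure at least $\|u\|_2^{-2}$. Together with Plancherel's formula and the Cauchy--Schwarz inequality, this gives
\begin{equation}\label{eq:V}
V(A)\le C(1+\operatorname{diam}A)^d,\qquad\Leb(A-A'+B_2)\ge\sqrt{V(A)V(A')}.
\end{equation}

We measure only the part of the chain near a given point, so as to ignore brief long excursions. Let $\rho_s(n)$ be the least $\rho$ such that, for each $1\le k\le n$,
\[
|S_{s+t}-S_{s-t}|\le\rho\quad\text{for at least half of the }t\in\{1,\dots,k\}.
\]
Fix $\cX_*$ and $L_0$ as in (A3), and put
\[
\cA_s(n)=\{S_t:\ |t-s|<n,\ X_{t+1}\in\cX_*,\ |S_t-S_s|\le\rho_s(n)\},\qquad V_s(n)=V(\cA_s(n)).
\]
Both $\rho_s(n)$ and $V_s(n)$ are nondecreasing in $n$. They are rotation-invariant functions of $X_{(s-n,s+n]}$.

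\begin{proposition}\label{prop:growth}
For every $\e>0$ there are $\eta>0$ and a power of two $L\ge2$ such that every $(2L,\eta)$-regular $m$ satisfies
\[
Q\big(V_0(Lm)\ge L^{2-\e}V_0(m)\big)\ge1-\e .
\]
\end{proposition}

\subsection{Proof of Proposition \ref{prop:growth}}

We choose large powers of two $\Lambda$, $M$, $K$ in this order, and then a small $\eta$. The number $M$ is given by Lemma \ref{lem:joint}(iii), with $\Lambda'=14\Lambda^3$ and with $1/\Lambda$ in place of $\e$. Put
\[
\ell=\Lambda m,\qquad b=2K\ell,\qquad h=K/\Lambda,\qquad L=16MK\Lambda ,
\]
so that $Lm=8Mb$. Choose $c_1>0$ with $Q(|S_2|<c_1)\le1/\Lambda$. Unless stated otherwise, constants may depend on $\Lambda$, $L_0$ and the chain, but not on $K$ or $m$.

Let $s$ be uniform on $(0,K\ell]$ and independent of the chain. An event is called \emph{likely} if its complement has probability at most an absolute constant times $1/\Lambda$. By stationarity, it suffices to show that $V_s(Lm)\ge L^{2-\e}V_s(m)$ is likely.

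\step1 We cut the chain into blocks.

Block $i$ is the time interval $((i-1)\ell,i\ell]$, for $1\le i\le K$. Its bond is $T_i=S_{i\ell}-S_{(i-1)\ell}$, and $r_i=|T_i|$. Define $W_i$ as in Lemma \ref{lem:joint}(i) with $t_i=i\ell$. The $W_i$ determine all bonds. They also determine all pieces other than the first $m$ of each block, together with their positions. We call these pieces retained. The law $\widetilde Q$ of $(g_iW_i)_{i\le K}$ is within $K\eta$ of the law of $(W_i)_{i\le K}$.

A time $t$ in block $i$ is \emph{admissible} if
\[
(i-1)\ell+2m\le t\le i\ell-2m,\qquad|S_t-S_{(i-1)\ell}|\le\Lambda r_i,\qquad c_1\le\rho_t(m)\le2\Lambda r_i .
\]
This is a rotation-invariant property of $W_i$.

We claim that $s$ is likely to be admissible. Let $\mathcal F_i$ be the set of $t\in[(i-1)\ell,i\ell-m]$ with $|S_t-S_{(i-1)\ell}|>\Lambda r_i$. By Lemma \ref{lem:joint}(ii), $E|\mathcal F_i|\le2\ell/\Lambda$. Suppose that $t$ satisfies the first condition and $\rho_t(m)>2\Lambda r_i$. Then for some $k\le m$,
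\[
|\mathcal F_i\cap[t-k,t+k]|>k/2\ge(2k+1)/6 .
\]
By the Hardy--Littlewood maximal inequality there are at most $18|\mathcal F_i|$ such $t$. Finally $\rho_t(m)\ge|S_{t+1}-S_{t-1}|$, so the claim follows from the choice of $c_1$.

\step2 We select the blocks of largest volume.

Let $v_i$ be the maximum of $V_t(m)$ over the admissible $t$ in block $i$, with $v_i=0$ if there is none. Let $v$ be the $h$-th largest of $v_1,\dots,v_K$. Fewer than $h$ blocks have $v_i>v$, so $V_s(m)\le v$ is likely. It remains to show that $V_s(Lm)\ge L^{2-\e}v$ is likely. We may restrict attention to the event $v>0$, and we put $r=v^{1/d}$.

Let $i_1<\dots<i_h$ be the first $h$ indices with $v_i\ge v$. These are the selected blocks. Let $A_p=\cA_t(m)$ for the first admissible $t$ attaining $v_{i_p}$. Let $\varphi_p$ be an optimal density on $A_p$, with ties broken lexicographically in the order of time. All these choices commute with rotations of the individual $W_i$. We have
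\[
\|\varphi_p*\varphi_p\|_2^2\le1/v,\qquad A_p\subset S_{(i_p-1)\ell}+B_{3\Lambda r_{i_p}} .
\]
By admissibility and \eqref{eq:V}, there is $c_2>0$ such that
\begin{equation}\label{eq:bond}
r_{i_p}\ge c_2r,\qquad r_{i_p}\ge c_1/(2\Lambda).
\end{equation}

Set $\Lambda_1=7\Lambda+2\Lambda L_0/c_1$ and $\theta=c_2/(10\Lambda_1)$. Let $\mathcal C$ be the event that $v>0$ and that, for some $p<q$,
\begin{equation}\label{eq:closable}
r_i\le\sigma:=\theta(q-p-1)r\quad\text{for all }i_p\le i\le i_q .
\end{equation}
This event has the same probability under $Q$ and $\widetilde Q$.

\step3 We show that $\mathcal C$ is rare, because it leads to collisions.

Let $\mathcal I$ be the event that two retained pieces in different blocks have interaction at least $1/L_0$. Such pieces are more than $m$ apart in time. So
\[
Q(\mathcal I)\le L_0K\ell e_m\le L_0K\Lambda\eta .
\]

Fix $(W_i)$ in $\mathcal C$, a pair $p<q$ as in \eqref{eq:closable}, and the rotations of blocks $i_p$ and $i_q$. Put $A=A_p-S_{i_p\ell}$ and $A'=A_q-S_{(i_q-1)\ell}$. These sets do not depend on the other rotations, and $A-A'\subset B_{7\Lambda\sigma}$. The relative position of the two blocks is $\zeta=\sum_{i_p<i<i_q}g_iT_i$.

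By (A3), for each $z\in A-A'$ there is a subset of $z+B_{L_0}$, of measure at least $1/L_0$, such that $\mathcal I$ occurs when $\zeta$ lies in it. Let $\Gamma$ be the union of these subsets. By \eqref{eq:bond}, $\Gamma\subset B_{\Lambda_1\sigma}$. Considering a maximal subset of $A-A'$ with mutual distances greater than $2L_0$, and using \eqref{eq:V}, we obtain
\[
\Leb(\Gamma)\ge c\,\Leb(A-A'+B_2)\ge cv .
\]

The sum $\zeta$ has at most $K$ terms, each of length at most $\sigma$. Their total length is at least $(q-p-1)c_2r=10\Lambda_1\sigma$. By Lemma \ref{lem:dens}(ii), the density of $\zeta$ is at least $c(K)\sigma^{-d}$ on $B_{\Lambda_1\sigma}$. Since $\sigma\le\theta Kr$, the probability that $\zeta\in\Gamma$ is at least some $c'(K)>0$. Thus
\[
c'(K)\,Q(\mathcal C)\le\widetilde Q(\mathcal I)\le(L_0\Lambda+1)K\eta .
\]
For small $\eta$, the complement of $\mathcal C$ is therefore likely.

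\step4 We bound the additive energy of the selected blocks outside $\mathcal C$.

Assume that $v>0$ and that $\mathcal C$ fails, and let $k=q-p\ge30$. The selected indices strictly between $i_p$ and $i_q$ contain five disjoint runs of length $\lfloor(k-1)/5\rfloor$. Since \eqref{eq:closable} fails for each run, there are five bonds strictly between $i_p$ and $i_q$ of length at least $\theta kr/10$. Put
\[
\mathcal E=\sum_{p_1,p_2,p_3,p_4=1}^h\langle\varphi_{p_1}*\varphi_{p_2},\,\varphi_{p_3}*\varphi_{p_4}\rangle_{L^2}.
\]
By Plancherel's formula and H\"older's inequality, each term lies in $[0,1/v]$.

For a given term, order its indices as $q_1\le q_2\le q_3\le q_4$, and let $k=\max(q_2-q_1,\,q_4-q_3)$. If $k\ge30$, take five long bonds in a gap attaining this maximum. Condition on $(W_i)$ and on all rotations except those five. The sum $\zeta'$ of the five rotated bonds translates either exactly one or exactly three of the four densities. So the term equals $u(\pm\zeta')$ for a fixed probability density $u$. Its conditional expectation is at most the supremum of the density of $\zeta'$, which is at most $C(kr)^{-d}$ by Lemma \ref{lem:dens}(i).

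Since $d\ge2$, the expectation of $\mathcal E$ over the rotations is at most
\[
\frac{Ch^2}{v}\sum_{0\le k_1,k_2\le h}(1+\max(k_1,k_2))^{-d}\le\frac{Ch^2\log h}{v}.
\]
Apply Markov's inequality, pass from $\widetilde Q$ to $Q$, and use (Step 3). We find that it is likely that $v=0$ or
\begin{equation}\label{eq:energy}
\mathcal E\le C\Lambda h^2(\log h)/v .
\end{equation}

\step5 We show that many of the sets $A_p$ are contained in $\cA_s(Lm)$.

Put $R=|S_b|$. Call block $i$ near if $|S_{(i-1)\ell}|$ and $|S_{i\ell}|$ are at most $\Lambda^2R$. By Lemma \ref{lem:joint}(ii), each block fails to be near with probability at most $3\Lambda^{-2}$. So it is likely that the block of $s$ is near and that at most $h/2$ blocks are not near.

In a near block, $r_i\le2\Lambda^2R$. Hence its admissible points lie in $B_{7\Lambda^3R}$, and so does $A_p$ if the block is selected.

Suppose that $\rho_s(Lm)\le14\Lambda^3R$. Then at least a third of the $t\in(2Mb,8Mb]$ satisfy $|S_{s+t}-S_{s-t}|\le14\Lambda^3R$. By Lemma \ref{lem:joint}(iii), each such inequality has probability at most $2/\Lambda$. Therefore $\rho_s(Lm)>14\Lambda^3R$ is likely.

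On the intersection of the likely events above, if $v>0$, then $\cA_s(Lm)$ contains at least $h/2$ of the sets $A_p$. Averaging the corresponding $\varphi_p$ and using \eqref{eq:energy}, we get
\[
V_s(Lm)\ge\frac{(h/2)^4}{\mathcal E}\ge\frac{ch^2}{\log h}\,v .
\]
The ratio $L/h$ does not depend on $K$. So the right-hand side is at least $L^{2-\e}v$ for large $K$. \qed

\section{Proof of Theorem \ref{thm:lower}}\label{sec:lower}

Let $\e$ be small. Since $Q_1\ll\pi$, we can choose $\cX_*$ with $Q(X_1\notin\cX_*)\le\e$. Take $L$ and $\eta$ from Proposition \ref{prop:growth}.

Assume $a_N\le\delta\log N$, with $\delta\le\e$ to be chosen. We may also assume $E_ND_N\le N$. By \eqref{eq:ent} and \eqref{eq:budget},
\begin{equation}\label{eq:transfer}
E\log(1+D_N)\le\delta\log N+\log(1+E_ND_N)\le2\log N .
\end{equation}
Let $k$ be the largest integer with $2L^k\le N$. By Proposition \ref{prop:pivot}, if $\delta$ is small and $N$ is large, then at least $(1-\e)k$ of the numbers $1,L,\dots,L^{k-1}$ are $(2L,\eta)$-regular.

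On $\{X_1\in\cX_*\}$ we have $V_0(1)=V(\{0\})=:v_*>0$. On this event all increments of $i\mapsto\log V_0(L^i)$ are nonnegative. Hence Proposition \ref{prop:growth} gives
\[
E\log^+\frac{V_0(L^k)}{v_*}\ge(1-\e)k\,(1-2\e)(2-\e)\log L\ge(2-7\e)\log N-C .
\]
By \eqref{eq:V} and stationarity, the left-hand side is at most $d\,E\log(1+D_N)+C$. Combining this with \eqref{eq:transfer}, we obtain $E_ND_N\ge N^{2/d-5\e}$ for large $N$. Since $\e$ is arbitrary, the theorem follows. \qed

\section{Proof of Theorem \ref{thm:upper}}\label{sec:upper}

Suppose that $\chi_N\le N^{1+c}$ and $E_ND_N>N^{1-c}$, where $c$ is small and $N$ is large in terms of $c$ and the chain. We derive a contradiction. In this section $O(\cdot)$ hides only absolute constants, and $\En(s)$ denotes the Shannon entropy of a discrete variable $s$. For an interval $I=(u,v]$ put $T(I)=S_v-S_u$, which is almost surely nonzero.

\step1 We find a stretched interval.

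Let $\Sigma=\sum_{i\le N}|X_i(1)|^2$. We have $P_N\le\mu^{-N}\pi^{\otimes N}$. So (A1) gives a constant $C_0$ with $E_N\Sigma\le C_0N$ and $P_N(\Sigma>C_0N)\le e^{-N}$. Since $D_N^2\le N\Sigma$, the Paley--Zygmund inequality yields
\[
P_N\big(D_N\ge N^{1-c}/2,\ \Sigma\le C_0N\big)\ge N^{-2c}/(8C_0).
\]

Choose $k$ with $N^{1-3c}/4<4^k\le N^{1-3c}$. Cut $(0,N]$ into at most $4N^{3c}$ consecutive intervals of length $4^k$ and a shorter remainder. On the above event, every increment of $S$ over at most $4^k$ steps is bounded by $(C_0N4^k)^{1/2}\le N^{1-c}/4$. So one of the full intervals satisfies $|T(I)|\ge N^{1-5c}$. Hence there is a deterministic interval $I_0$ of length $4^k$ such that
\[
\Omega=\{|T(I_0)|\ge N^{1-5c},\ \Sigma\le C_0N\}\quad\text{has}\quad P_N(\Omega)\ge N^{-6c}.
\]
From now on $X=(X_1,\dots,X_N)$ has the rotation-invariant law $P_N(\,\cdot\,|\Omega)$.

\step2 We choose a random time.

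Given $X$ and $I_j$, let $I_{j+1}$ be one of the four quarters of $I_j$, chosen with probability proportional to $|T(\cdot)|$. Then $I_k=\{s\}$ for a random time $s$, which determines all the $I_j$. Given $I_j$ and $X_{I_j}$, the time $s$ is independent of the rest of $X$.

For an interval $I$ with quarters $I^1,\dots,I^4$, put $\tau(I)=\sum_i|T(I^i)|/|T(I)|\ge1$. The conditional probability of choosing $s$ is
\[
\frac{|X_s(1)|}{|T(I_0)|}\prod_{j<k}\tau(I_j)^{-1}.
\]
In particular $E|X_s(1)|\le E[\Sigma/|T(I_0)|]\le C_0N^{5c}$. Taking logarithms and using Jensen's inequality, we get
\begin{equation}\label{eq:Hs}
\En(s|X)\ge(1-11c)\log N+\sum_{j<k}E\log\tau(I_j).
\end{equation}
Put $h_j=\log4-\En(I_{j+1}|X,I_j)\ge0$. Since $\sum_jh_j=k\log4-\En(s|X)$, it follows that
\begin{equation}\label{eq:straight}
\sum_{j<k}\big(h_j+E\log\tau(I_j)\big)\le11c\log N .
\end{equation}

Next we bound the information across $s$. By \eqref{eq:ent} and \eqref{eq:Hs},
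\[
Ea_s\le\log\chi_N-\En(s)\le12c\log N ,
\]
and the same bound holds for $Ea_{N-s}$. Also $\MI(X;s)\le11c\log N$. For each $n$ we have $P_N\le e^{a_n+a_{N-n}}P_n\otimes P_{N-n}$. Mutual information is at most the relative entropy with respect to any product measure. Therefore
\begin{equation}\label{eq:across}
\MI(X_{\le s};X_{>s}|s)\le\MI(X;s)-\log P_N(\Omega)+E[a_s+a_{N-s}]\le41c\log N .
\end{equation}

\step3 We distribute \eqref{eq:across} over the scales.

At level $j$ write $I=I_j$ and $J=I_{j+1}$. Let $I^-$ and $I^+$ be the parts of $I$ before and after $J$. Write $X_{<J}$ and $X_{>J}$ for all pieces before and after $J$. Define the nonnegative numbers
\begin{gather*}
m_j=\MI(X_{I^-};X_{>J}|X_J,J),\qquad m_j'=\MI(X_{<J};X_{I^+}|X_J,J),\\
w_j=\MI(X_{<J};X_{>J}|J)-\MI(X_{<I};X_{>I}|J).
\end{gather*}

By the conditional independence noted in (Step 2), $m_j$ is unchanged if we also condition on $s$. So
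\[
m_j\le\MI(X_{I^-};X_{>s}|X_{J\cap(0,s]},s).
\]
By the chain rule, $\sum_jm_j$ is at most the left-hand side of \eqref{eq:across}. The same argument applies to $\sum_jm'_j$.

Put $u_j=\MI(X_{<I_j};X_{>I_j}|I_j)$. Then
\[
u_j\le\MI(X_{<I};X_{>I}|J)+\MI(J;X|I),\qquad\MI(J;X|I)\le h_j .
\]
Hence $w_j\le u_{j+1}-u_j+h_j$. Moreover $u_k$ is bounded by \eqref{eq:across}.

Since $k\ge\frac12\log N$, these bounds and \eqref{eq:straight} give a level $j$ with
\[
h_j+E\log\tau(I_j)+m_j+m_j'+w_j=O(c).
\]
Each term is an average of nonnegative quantities over the value of $I_j$. We fix a value $I$ for which the same bound holds conditionally on $I_j=I$.

\step4 We apply Lemma \ref{lem:sym}.

Let $R$ be the law of $X$ given $I_j=I$, and $R_i$ its law given $I_{j+1}=I^i$. Put $q_i=|T(I^i)|/\sum_l|T(I^l)|$. The bound on $h_j$ and Pinsker's inequality give $E_R|q_i-\frac14|=O(\sqrt c)$. So each quarter has conditional probability at least $\frac15$, and $\|R_i-R\|=O(\sqrt c)$. Set
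\[
B=X_{I^1},\qquad A=X_{I^3},\qquad C=X_{>I},\qquad D=X_{<I}.
\]
By the chain rule, each of the following quantities is $O(c)$:
\[
\begin{array}{lll}
\MI(A;D|B)&\text{under }R_1,&\text{by the bound on }m_j';\\
\MI(A;B|C)&\text{under }R_2,&\text{by the bound on }w_j;\\
\MI(B;C|A)&\text{under }R_3,&\text{by the bound on }m_j;\\
\MI(A;C|B,D)&\text{under }R_4,&\text{by the bound on }w_j.
\end{array}
\]
We pass from $\MI$ to $\fd$, then from $R_i$ to $R$, and use the second inequality in \eqref{eq:d}. This shows that under $R$ the three quantities in Lemma \ref{lem:sym} are $O(\sqrt c)$.

The law $R$ is $G$-invariant, and it has a density with respect to a product measure. So the lemma applies. Averaging its conclusion over $g$, we obtain
\[
R\big(T(I^1)\cdot T(I^3)>0\big)\le\tfrac12+O(c^{1/6}).
\]

On the other hand, let $\vartheta_i$ be the angle between $T(I^i)$ and $T(I)$. Then
\[
\sum_iq_i(1-\cos\vartheta_i)=1-\tau(I)^{-1}\le\log\tau(I).
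\]
So with $R$-probability $1-O(\sqrt c)$, all $q_i\ge\frac15$ and all four angles are less than $45^\circ$. On this event $T(I^1)\cdot T(I^3)>0$. For a sufficiently small absolute constant $c$, this is a contradiction. \qed

\appendix

\section{Some estimates of densities}

\subsection{Sums of randomly rotated vectors}

\begin{lemma}\label{lem:dens}
Let $u_i$ be independent and uniform on the unit sphere of $\R^d$, $d\ge2$. Let $\zeta=\sum_ir_iu_i$ be a finite sum with deterministic $r_i\ge0$.
\begin{enumerate}
\item[(i)] If $k\ge5$ of the $r_i$ are at least $r>0$, then $\zeta$ has a continuous density bounded by $c_kr^{-d}$. Here $c_k\to0$ as $k\to\infty$.
\item[(ii)] Let $\Lambda_1\ge2$. If there are at most $K$ terms, all $r_i\le1$, and $\sum_ir_i\ge10\Lambda_1$, then the density is at least $c(K,\Lambda_1)>0$ on $B_{\Lambda_1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Put $\psi(t)=\sup_{|\xi|\ge t}|Ee^{i\xi\cdot u_1}|$. Then $\psi(t)<1$ for $t>0$, and $\psi(t)\le Ct^{-(d-1)/2}$. So $\psi(|\xi|)^5$ is integrable on $\R^d$. The claim follows from Fourier inversion and dominated convergence.

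(ii) Split the terms into two groups, each of total length at least $4\Lambda_1$. Each group has five lengths at least $1/K$, so its sum has a continuous density.

The support of this sum is connected and rotation-invariant. It contains $0$ by the polygon inequality. So it is a ball of radius at least $4\Lambda_1$, and the density is positive on a dense open subset of that ball. The convolution of the two densities is therefore positive on $B_{\Lambda_1}$.

By the Fourier bound in (i), the density of $\zeta$ is jointly continuous in the point and in the lengths. Compactness completes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{prop:edw}}

Let $X_i(t)=\omega_{i-1+t}-\omega_{i-1}$ and $\pi=P_1$. For two paths $x,y$ put
\[
J^a(x,y)=\int_0^1\!\!\int_0^1p_a(x(s)-y(t))\,\dd s\,\dd t ,
\]
and let $J^a_{ij}=J^a(S_{i-1}+X_i,S_{j-1}+X_j)$.

We show below that $J^a_{ij}$ converges in $L^1(\pi^{\otimes j})$ as $a\searrow0$, for all $i<j$. Choose a sequence $a(k)\to0$ along which all these limits hold almost surely, and set $\alpha=\lambda\liminf_kJ^{a(k)}$. We must check (A1)--(A3) and the identity
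\begin{equation}\label{eq:concat}
Z_NP_N=Z_1^Ne^{-U_N}\pi^{\otimes N},
\end{equation}
where $Z_N$ and $P_N$ are those of the Edwards model.

\medskip\noindent{\bf The identity for $d=2$.}
Under $\nu_0$, the $J^a_{ij}$ converge in $L^2$ to the mutual intersection local times $J_{ij}$ \cite{LeG85}. The density of $\pi$ lies in every $L^q(\nu_0)$, $q<\infty$, which gives the convergence under $\pi^{\otimes j}$. By the definition of $Y_N$,
\[
Y_N=\sum_iY_1(X_i)+\sum_{i<j}\Big(J_{ij}-\int J_{ij}\,\dd\nu_0\Big).
\]
Integration of $1/(2\pi(t-s))$ shows that the sum of the means is $(2\pi)^{-1}N\log N$. Together with \eqref{eq:Z2}, this proves \eqref{eq:concat}.

\medskip\noindent{\bf The identity for $d=3$.}
We use the following known facts about \eqref{eq:Z3}. The constants do not depend on $\e\in(0,1)$.
\begin{enumerate}
\item[(W1)] $M^\e_1\to Z_1\pi$ weakly, with $0<Z_1<\infty$ (see \cite{Bol93} and \cite[Section 3.1]{AKLN}).
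\item[(W2)] For $t\le1$, the $n$-point densities of $M^\e_t$ are at most $C_n$ times those of Brownian motion with doubled variance \cite[Lemma 3.1]{AKLN}.
\item[(W3)] Fix $\theta\in(0,1)$, and let $\Phi=\iint_{v-u\ge\theta}\phi(\omega_v-\omega_u)\,\dd u\,\dd v$, with $u,v\in[0,1]$ and $\phi$ bounded. Then for some $C,\tilde\delta>0$ and all $\e'\le\e$,
\[
\Big|\int\Phi\,\dd M_1^\e-\int\Phi\,\dd M_1^{\e'}\Big|\le C\|\phi\|_\infty\e^{\tilde\delta}
\]
\cite[Lemma 3.2]{AKLN}.
\item[(W4)] For $q>1$, the density of $M_1^\e$ has norm at most $C_q\e^{-\lambda^2/(q-1)}$ in $L^{q/(q-1)}(\nu_0)$ \cite[proof of Theorem 4.1]{AKLN}.
\end{enumerate}

Put $\sigma^\e_t(\xi)=\int|\int_0^te^{i\xi\cdot\omega_u}\dd u|^2\,\dd M_t^\e$. By (W2) and Plancherel's formula, $\sigma_t^\e$ is bounded in $L^2(\R^3)$. For the same reason, pairs of times at distance less than $\theta$ contribute at most $C\theta^{1/4}$ to this norm.

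For $t=1$ the remaining part is $2\int\Phi\,\dd M_1^\e$ with $\phi(x)=\cos(\xi\cdot x)$. For even $q$ we have $\int\Phi^q\dd\nu_0\le C_q|\xi|^{-2q}$. Indeed, once the $2q$ times are ordered, $q$ of the increments between them carry an odd multiple of $\xi$, and each of these yields a factor $C|\xi|^{-2}$.

We now argue as in \cite[Section 4]{AKLN}. Use (W4) with large $q$ when $\e\ge|\xi|^{-2/\tilde\delta}$, and (W3) for smaller $\e$. This gives $|\int\Phi\,\dd M_1^\e|\le C_\theta|\xi|^{-7/4}$ for $|\xi|\ge2$. Consequently
\begin{equation}\label{eq:tail}
\lim_{R\to\infty}\sup_\e\int_{|\xi|>R}\sigma_1^\e(\xi)^2\,\dd\xi=0 .
\end{equation}

We have $M_N^\e=\exp(-\lambda\sum_{i<j}\hat J^\e_{ij})(M_1^\e)^{\otimes N}$, where $\hat J^\e_{ij}$ is the part of $J^\e_{0,N}$ coming from pieces $i$ and $j$. Let $\e<\eta<1$. By (W2), deleting the initial time interval of length $\eta$ from piece $j$ changes $\hat J_{ij}^\e$ and $J^a_{ij}$ by at most $C\eta^{1/2}$ in $L^1((M_1^\e)^{\otimes N})$.

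After this deletion the cut-off plays no role. Moreover $M_1^\e\le M_\eta^\e\otimes M^\e_{1-\eta}$, and the endpoint density of $M^\e_\eta$ is at most $C\eta^{-3/2}$. Integrate over this endpoint and use Plancherel's formula and Fatou's lemma. The squared $L^2$-distance between the two remaining integrals is then at most
\[
C\eta^{-3/2}\int(1-e^{-a|\xi|^2/2})^2\,\sigma_1^\e(\xi)\,\sigma^\e_{1-\eta}(\xi)\,\dd\xi .
\]
By \eqref{eq:tail} and the Cauchy--Schwarz inequality, this tends to $0$ with $a$, uniformly in $\e$. Thus
\[
\lim_{a\searrow0}\limsup_{\e\searrow0}\int|\hat J^\e_{ij}-J^a_{ij}|\,\dd(M_1^\e)^{\otimes N}=0 .
\]
The functions $J^a_{ij}$ are bounded and continuous. So (W1) shows that they are Cauchy in $L^1(\pi^{\otimes N})$, and that $M^\e_N$ converges weakly to the right-hand side of \eqref{eq:concat}.

\medskip\noindent{\bf The conditions (A1)--(A3).}
Condition (A1) follows from the Cauchy--Schwarz inequality for $d=2$, and from (W2) for $d=3$.

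For (A2), condition every piece on an event $\{x^{(1)}(1)\ge c,\ \|x\|_\infty\le C\}$ of positive probability. Then $\alpha_{ij}=0$ unless $j-i$ is bounded, and the remaining $\alpha_{ij}$ have bounded means. Jensen's inequality gives $Z_N\ge e^{-C'N}$.

For (A3), let $u_{xy}$ be the law of $x(s)-y(t)$ for independent uniform $s,t\in[0,1]$. For Brownian motion, the density of $\omega_{t_1}-\omega_{t_2}-\omega_{t_3}+\omega_{t_4}$ is at most $C(b_1+b_3)^{-d/2}$. Here $b_1$ and $b_3$ are the first and last gaps between the ordered times. This bound is integrable for $d\le3$, so $u_{xx}$ almost surely has a density in $L^2$. The same holds under $\pi$, by absolute continuity for $d=2$ and by (W2) for $d=3$.

Take $\cX_*=\{\|x\|_\infty\le L,\ \|u_{xx}\|_2\le L\}$ with $L$ large. For $x,y\in\cX_*$, the density $u_{xy}$ is supported in $B_{2L}$, and $\|u_{xy}\|_2\le L$ by Plancherel's formula. So $u_{xy}\ge1/(2\Leb(B_{2L}))$ on a set of measure at least $1/(4L^2)$. Since $\alpha(x,z+y)=\lambda u_{xy}(z)$ for almost every $z$, (A3) follows. \qed

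\begin{thebibliography}{99}
\bibitem{AKLN} S. Albeverio, S. Kusuoka, S. Liang and M. Nakashima, Stochastic quantization of the three-dimensional polymer measure via the Dirichlet form method, arXiv:2311.05797.
\bibitem{APPP26} E. Arik\"ok, C. Panagiotis, N. Pischke and T. Powell, Quantitative sub-ballisticity of self-avoiding walk on $\Z^d$, arXiv:2610.40520.
\bibitem{BC04} R. Bass and X. Chen, Self-intersection local time: critical exponent, large deviations, and laws of the iterated logarithm, Ann. Probab. 32 (2004).
\bibitem{BBS15} R. Bauerschmidt, D. Brydges and G. Slade, Logarithmic correction for the susceptibility of the 4-dimensional weakly self-avoiding walk, Comm. Math. Phys. 337 (2015).
\bibitem{Bol93} E. Bolthausen, On the construction of the three dimensional polymer measure, Probab. Theory Related Fields 97 (1993).
\bibitem{BS85} D. Brydges and T. Spencer, Self-avoiding walk in 5 or more dimensions, Comm. Math. Phys. 97 (1985).
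\bibitem{CF03} J. Crutchfield and D. Feldman, Regularities unseen, randomness observed: levels of entropy convergence, Chaos 13 (2003).
\bibitem{CK11} I. Csisz\'ar and J. K\"orner, \emph{Information Theory}, 2nd ed., Cambridge University Press, 2011.
\bibitem{DH13} H. Duminil-Copin and A. Hammond, Self-avoiding walk is sub-ballistic, Comm. Math. Phys. 324 (2013).
\bibitem{DS12} H. Duminil-Copin and S. Smirnov, The connective constant of the honeycomb lattice equals $\sqrt{2+\sqrt2}$, Ann. of Math. 175 (2012).
\bibitem{Edw65} S. F. Edwards, The statistical mechanics of polymers with excluded volume, Proc. Phys. Soc. 85 (1965).
\bibitem{HS92} T. Hara and G. Slade, Self-avoiding walk in five or more dimensions I, Comm. Math. Phys. 147 (1992).
\bibitem{HoS12} M. Hochman and P. Shmerkin, Local entropy averages and projections of fractal measures, Ann. of Math. 175 (2012).
\bibitem{HHK97} R. van der Hofstad, F. den Hollander and W. K\"onig, Central limit theorem for the Edwards model, Ann. Probab. 25 (1997).
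\bibitem{Hut18} T. Hutchcroft, The Hammersley--Welsh bound for self-avoiding walk revisited, arXiv:1708.09460.
\bibitem{KV83} V. Kaimanovich and A. Vershik, Random walks on discrete groups: boundary and entropy, Ann. Probab. 11 (1983).
\bibitem{LeG85} J.-F. Le Gall, Sur le temps local d'intersection du mouvement brownien plan et la m\'ethode de renormalisation de Varadhan, S\'eminaire de Probabilit\'es XIX (1985).
\bibitem{Lu26} Z. Lu, Counting and displacement of square-lattice self-avoiding walks, arXiv:2612.12470.
\bibitem{MS88} N. Madras and A. Sokal, The pivot algorithm, J. Stat. Phys. 50 (1988).
\bibitem{MG11} M. Metlitski and T. Grover, Entanglement entropy of systems with spontaneously broken continuous symmetry, arXiv:1112.5166.
\bibitem{Nie82} B. Nienhuis, Exact critical point and critical exponents of $O(n)$ models in two dimensions, Phys. Rev. Lett. 49 (1982).
\bibitem{OAI26} OpenAI, Mass and covering exponents for fixed-length honeycomb walks, preprint (2026), github.com/openai/math.
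\bibitem{Sla18} G. Slade, Critical exponents for long-range $O(n)$ models below the upper critical dimension, Comm. Math. Phys. 358 (2018).
\bibitem{Sla19} G. Slade, Self-avoiding walk, spin systems, and renormalization, arXiv:1808.04476.
\bibitem{Var69} S. R. S. Varadhan, Appendix to K. Symanzik, Euclidean quantum field theory, in \emph{Local Quantum Theory}, Academic Press, 1969.
\bibitem{Wes80} J. Westwater, On Edwards' model for long polymer chains, Comm. Math. Phys. 72 (1980).
\end{thebibliography}

\end{document}
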